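\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Vc}{\mathcal{V}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[The number of bouncing ball modes in the stadium]{On the asymptotic number of bouncing ball modes in the Bunimovich stadium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The bouncing ball states of the Bunimovich stadium are labelled by a transverse quantum number $n$ and a longitudinal one $m$. We prove that, on average over the length of the stadium, the spectral measure of such a state has width of exact order $m^2/\sqrt n$ when $m\leq c\sqrt n$. We then count the states in this range, below energy $E$, that are carried by one eigenfunction whose eigenvalue lies within a bounded distance of the predicted value. For almost every length their number is $E^{5/8+o(1)}$. The exponent proposed for the stadium in the physics literature is $3/4$.
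\end{abstract}

\maketitle

\section{Introduction}

For $t>0$ let $H_t=-\Delta$ be the Dirichlet Laplacian on
\begin{equation*}
\Omega_t=\{(x,y)\colon -t<x<1,\ 0<y<b(x)\},\qquad b(x)=\sqrt{1-x_+^2}.
\end{equation*}
This is a quarter of the Bunimovich stadium, and its eigenfunctions are those of the full stadium that are odd in both axes. The billiard is ergodic \cite{Bun}, so a density one subsequence of eigenfunctions equidistributes \cite{GL}. Exceptions are expected near the orbits that bounce vertically in the rectangle $(-t,0)\times(0,1)$. They are modelled on the normalised states and energies
\begin{equation*}
\phi_{n,m}=\frac{2}{\sqrt t}\sin\Big(\frac{\pi m(x+t)}{t}\Big)\sin(\pi ny)\,\mathbf 1_{x<0},\qquad E_{n,m}(t)=\pi^2n^2+\frac{\pi^2m^2}{t^2}.
\end{equation*}

Building on an argument of O'Connor and Heller \cite{OH}, Hassell \cite{Has} showed that for almost every length some semiclassical measure gives positive mass to these orbits. Li and Liu \cite{LL} and Han \cite{Han} showed that equidistribution then fails in position space as well. Li and Zworski \cite{LZ} obtained eigenfunctions that concentrate in the rectangle, for almost every member of a family of stadia with elliptical wings.

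These results produce a sequence of eigenfunctions. Our subject is how many of the $\phi_{n,m}$ survive in the spectrum. Tanner \cite{Tan} and B\"acker, Schubert and Stifter \cite{BSS} predicted that those with $m\lesssim\sqrt n$ do, which gives $E^{3/4}$ modes below energy $E$. L\"ock, B\"acker and Ketzmerick \cite{LBK} proposed a general criterion: a state survives when its decay rate, that is, the width of its spectral line, is below the mean level spacing, which is of order one. For billiards with a right-angled corner at the end of the rectangle they derived heuristically the rate $m^2/\sqrt n$, and hence the exponent $5/8$. For the stadium they found numerically a rate close to $m^2/n$, which leads again to $3/4$. We know of no proof of any of these laws. We determine the order of the averaged width for the stadium, and find that the exponent given by this criterion is $5/8$.

\subsection{Main results}

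Throughout, $T\subset(0,\infty)$ is a fixed compact interval, on which constants may depend, and
\begin{equation*}
\Gamma_{n,m}=m^2/\sqrt n .
\end{equation*}
We allow the predicted energies to be corrected. Fix $A\geq0$ and any functions $\mathcal E_{n,m}\in C^1(T)$ with
\begin{equation}\label{eqn:pred}
|\mathcal E_{n,m}-E_{n,m}|+|\partial_t(\mathcal E_{n,m}-E_{n,m})|\leq A\Gamma_{n,m}.
\end{equation}
For instance, one may replace $t$ in $E_{n,m}$ by an effective length $t+l_{n,m}$ with $l_{n,m}=\mathcal O(n^{-1/2})$, to account for penetration into the wing. Fix also $\theta\in(0,1)$ and $d>0$. We say that $(n,m)$ is \emph{realised} in $\Omega_t$ if $H_t$ has a normalised eigenfunction $u$, with eigenvalue $E'$, such that
\begin{equation}\label{eqn:realised}
|(u,\phi_{n,m})|^2\geq\theta\quad\text{and}\quad|E'-\mathcal E_{n,m}(t)|\leq d .
\end{equation}
Let $N_t(E)$ be the number of realised pairs with $m\leq c\sqrt n$ and $E_{n,m}(t)\leq E$. The number of all pairs in this range is of order $E^{3/4}$.

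\begin{theorem}\label{thm:count}
Let $c>0$ be sufficiently small, depending on $T$ and $A$. Then $\int_TN_t(E)\dd t\lesssim E^{5/8}$, and for almost every $t\in T$
\begin{equation*}
E^{5/8}(\log E)^{-4}\lesssim_t N_t(E)\lesssim_t E^{5/8}(\log E)^{2}\quad\text{as }E\rightarrow\infty .
\end{equation*}
Moreover, for almost every $t\in T$, the following holds for a density one set of the pairs with $m\leq n^{1/4}(\log n)^{-4}$. The operator $H_t$ has a simple eigenvalue within $(\log n)^{-4}$ of $E_{n,m}(t)$, and its normalised eigenfunction satisfies $|(u,\phi_{n,m})|^2\geq1-(\log n)^{-2}$.
\end{theorem}

The second result concerns the spectral measure of $\phi_{n,m}$, centred at its energy,
\begin{equation*}
\mu^t_{n,m}(B)=\|\mathbf 1_B(H_t-E_{n,m}(t))\phi_{n,m}\|^2,\qquad B\subset\R .
\end{equation*}
It says that, after averaging in $t$, this measure lives on the scale $\Gamma_{n,m}$ and on no smaller one.

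\begin{theorem}\label{thm:width}
There are $c_0,C,n_0>0$ with the following property. Let $n\geq n_0$, $1\leq m\leq c_0\sqrt n$, and let $J$ be an interval of length $2n^{-1/2}$ with centre in $T$. If $\lambda\in\R$, $\delta\geq n^{-2}$ and $|\lambda|+\delta\leq c_0m$, then
\begin{align}
\frac1{|J|}\int_J\mu^t_{n,m}\big([\lambda-\delta,\lambda+\delta]\big)\dd t&\leq C\,\frac{\delta}{\Gamma_{n,m}},\label{eqn:wide}\\
\frac1{|J|}\int_J\mu^t_{n,m}\big(\R\setminus[-\delta,\delta]\big)\dd t&\leq C\,\frac{\Gamma_{n,m}}{\delta}.\label{eqn:narrow}
\end{align}
\end{theorem}

Two limitations should be kept in mind. We say nothing about $m>c\sqrt n$. Also, our upper bound on $N_t$ uses both conditions in \eqref{eqn:realised}. If modes are counted by their overlap alone, as in the numerical count in \cite{LBK}, then Theorem \ref{thm:count} gives only the lower bound, and a matching upper bound remains open.

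The starting point is the method by which Read \cite{Read} counted the low-lying states of the confined Stark operator. One rescales at a distinguished boundary point, on the scale set by the curvature, and regards the operator as a one-dimensional one with an operator-valued potential. The transverse levels are kept discrete, artificial boundary conditions are imposed only in the longitudinal variable, and information on eigenfunctions comes from first-order perturbation theory. Here the distinguished point is the junction $(0,1)$. The new difficulty is that the relevant level is not the lowest one: it is coupled to $n-1$ propagating levels, and we must bound this coupling from both sides.

We also borrow the variation of the length from \cite{Has}, the use of Rellich identities in the wing from Burq, Hassell and Wunsch \cite{BHW}, and spectral averaging from the theory of random operators \cite{SW,CH}. The paraxial approximation comes from the theory of open resonators \cite{Wei}. A line width of the same order was predicted for polygonal billiards by Bogomolny and Schmit \cite{BS}.

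Section \ref{sec:rough} contains rough estimates for solutions in the wing. In Section \ref{sec:layer} we rescale at the junction and obtain the sharp bound on the coupling. Theorem \ref{thm:width} is proved in Section \ref{sec:width}, and Theorem \ref{thm:count} in Section \ref{sec:count}.

\section{Rough estimates in the wing}\label{sec:rough}

We begin with a heuristic, which is not used in the proofs. Put
\begin{equation*}
k=\pi n,\qquad \ell=\sqrt{2\pi/k}.
\end{equation*}
Near the junction the $n$th eigenvalue of the cross-section is $k^2/b(x)^2\approx k^2+k^2x_+^2$, so the curvature creates half of a harmonic well, of length scale $\ell$. The level $n-1$ propagates with wavelength about $\ell$, so nothing makes its coupling to the level $n$ small. One therefore expects the wing to lengthen the rectangle by a \emph{complex} amount of order $\ell$. This gives $E_{n,m}$ an imaginary part of order $m^2\ell$, which is small precisely when $m\ll n^{1/4}$. Summing over $n\lesssim\sqrt E$ gives $E^{5/8}$.

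Let $W=\Omega_t\cap\{x>0\}$ and $\Omega_\infty=\bigcup_t\Omega_t$. We extend functions by zero to the strip $\R\times(0,1)$ and write
\begin{equation*}
v_r(x)=\int_0^1v(x,y)a_r(y)\dd y,\qquad a_r(y)=\sqrt2\sin(\pi ry).
\end{equation*}
Levels $r<n$ are called open and levels $r>n$ closed. From now on $n$ is large, and $E$ is a complex number with
\begin{equation}\label{eqn:range}
|E-k^2|\leq k,\qquad|\Im E|\leq\sqrt k .
\end{equation}
Let $\xi_r=(E-\pi^2r^2)^{1/2}$ for $r<n$ and $\kappa_r=(\pi^2r^2-E)^{1/2}$ for $r>n$. Then
\begin{equation*}
\Re\xi_r\asymp|\xi_r|\asymp\sqrt{k(n-r)},\quad \Re\kappa_r\asymp|\kappa_r|\asymp\sqrt{r(r-n)},\quad |\Im\xi_r|+|\Im\kappa_r|\lesssim1 .
\end{equation*}

Let $\Vc_E$ be the space of solutions of $(\Delta+E)v=0$ in $\Omega_\infty$ that lie in $H^1(\Omega_t)$ for every $t$, vanish on $\partial\Omega_\infty$, and satisfy $v_r(x)=v_r(0)e^{\kappa_rx}$ for $x\leq0$ and $r>n$. On a bounded convex domain, an $H^1_0$ function with Laplacian in $L^2$ lies in $H^2$ \cite[Theorem 3.2.1.2]{Gri}. So these solutions are locally $H^2$ up to the boundary, which justifies the integrations by parts below. Define
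\begin{equation*}
s(x)=-\sqrt{1+b'(x)^2}\,\partial_\nu v(x,b(x))\quad\text{for }x<1,
\end{equation*}
where $\nu=(x_+,b(x))$ is the outer normal, and $s(x)=0$ for $x\geq1$. Green's formula gives $v_r''+(E-\pi^2r^2)v_r=a_r(b)s$, and the right side vanishes for $x\leq 0$. Hence
\begin{align}
v_r(x)&=\frac1{\xi_r}\int_{x_+}^1\sin(\xi_r(x'-x))\,a_r(b(x'))s(x')\dd x',&&r<n,\label{eqn:open}\\
v_r(x)&=-\frac1{2\kappa_r}\int_0^1e^{-\kappa_r|x-x'|}a_r(b(x'))s(x')\dd x',&&r>n.\label{eqn:closed}
\end{align}
We measure the Cauchy data at $x=0$ by
\begin{gather*}
P_r=|v_r'(0)|^2+|\xi_r|^2|v_r(0)|^2\quad(r<n),\qquad P_n=|v_n'(0)|^2+k|v_n(0)|^2,\\
P=\sum_{r\leq n}P_r,\qquad F=\sum_{r<n}\frac{P_r}{|\xi_r|}.
\end{gather*}
Thus $F$ measures the flux in the open levels, and $P\lesssim P_n+kF$.

\begin{lemma}\label{lem:rough}
Every $v\in\Vc_E$ satisfies
\begin{gather*}
\int_{-2\ell}^1(\ell+x_+)\,b\,|s|^2\dd x\lesssim P,\\
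\sup_{x\geq0}\int_0^1|v(x,y)|^2\dd y\lesssim k^{-1}P,\qquad \|v\|_{L^2(W)}^2\lesssim k^{-3/2}P .
\end{gather*}
\end{lemma}

\begin{proof}
Let $w(x),w_1(x),w_2(x)$ be the integrals of $|v|^2,|v_x|^2,|v_y|^2$ over the cross-section at $x$. Put $E_0=\Re E$, $\Pi=w_1-w_2+E_0w$ and $f=-i(\Im E)v$, so that $(\Delta+E_0)v=f$. Multiplying this equation by $\overline{v_x}$, $\overline v$ and $\chi(x)y\overline{v_y}$ and taking real parts gives
\begin{gather}
\Pi(x)=\int_x^1x'_+b|s|^2\dd x'-2\Re\iint_{x'>x}f\overline{v_x},\label{eqn:R1}\\
w''=4w_1-2\Pi,\label{eqn:R2}\\
\int\chi b^3|s|^2=\int\chi\,(2E_0w-\Pi)+2\Re\iint y\overline{v_y}\,(\chi'v_x+\chi f).\label{eqn:R3}
\end{gather}
We first prove the bounds with
\begin{equation*}
\mathcal P=P+w(0)+\sqrt k\,\|v\|_{L^2(W)}\|v_x\|_{L^2(W)}
\end{equation*}
in place of $P$. For $-3\ell\leq x\leq0$ we have $\Pi=\sum_r(|v_r'|^2+(E_0-\pi^2r^2)|v_r|^2)$. The levels $r\leq n$ contribute $\mathcal O(P)$, and a closed level contributes $2(\Im\kappa_r)^2|v_r|^2$. Together with \eqref{eqn:R1} this gives
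\begin{equation}\label{eqn:Pi}
\int_0^1xb|s|^2\dd x+\sup_{x\geq-3\ell}|\Pi(x)|\lesssim\mathcal P .
\end{equation}

Let $Q=\sum_{r>n}\Re\kappa_r|v_r(0)|^2$, so that $w'(0)=2Q+\mathcal O(k^{-1/2}P)$. Let $k^{-1/2}\leq L\leq1$. We integrate \eqref{eqn:R2} against $1-x/L'$ over $(0,L')$ and average over $L'\in[2L,3L]$. This yields
\begin{equation}\label{eqn:step1}
\int_0^Lw_1+\frac{w(0)}L+Q\lesssim L\mathcal P+L^{-2}\int_L^\infty w .
\end{equation}
The case $L=1$ shows that $\int_0^1w_1\lesssim\mathcal P$.

Next take $\chi=\zeta^2$ in \eqref{eqn:R3}, where $\zeta$ increases from $0$ at $L/2$ to $1$ at $L$, with $|\zeta'|\lesssim 1/L$. By \eqref{eqn:Pi}, the left side is $\mathcal O(\mathcal P/L)$ and $\int\chi w_2\lesssim k^2\int\chi w+\mathcal P$. For any $\varepsilon>0$ the last term in \eqref{eqn:R3} is bounded by
\begin{equation*}
\varepsilon\int\chi w_2+C_\varepsilon L^{-2}\int_0^Lw_1+C_\varepsilon k\int\chi w .
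\end{equation*}
Choosing $\varepsilon$ small and using \eqref{eqn:step1}, we obtain
\begin{equation*}
k^2\int_L^\infty w\lesssim\frac{\mathcal P}L+L^{-2}\int_0^Lw_1\lesssim\frac{\mathcal P}L+L^{-4}\int_L^\infty w .
\end{equation*}
The last term can be absorbed once $L\geq L_0=C_0k^{-1/2}$ with $C_0$ large. Hence, for $L_0\leq L\leq1$,
\begin{equation}\label{eqn:step2}
\int_L^\infty w\lesssim\frac{\mathcal P}{k^2L},\qquad\int_0^Lw_1+\frac{w(0)}L+Q\lesssim L\mathcal P .
\end{equation}
Since $|w'|\leq2\sqrt{ww_1}$, it follows that $w\lesssim\mathcal P/k$ on $[0,L_0]$. For $x\geq L_0$ the same bound follows from
\begin{equation*}
w(x)\leq\frac1x\int_x^{2x}w+2\Big(\int_x^{2x}w\int_x^{2x}w_1\Big)^{1/2}.
\end{equation*}
Therefore $\|v\|^2_{L^2(W)}\lesssim k^{-3/2}\mathcal P$. Inserting these bounds in the definition of $\mathcal P$ gives $\mathcal P\leq P+Ck^{-1/4}\mathcal P$, so $\mathcal P\lesssim P$.

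It remains to bound $s$ on $[-2\ell,\ell]$. The explicit form of the $v_r$ on $x\leq0$ and \eqref{eqn:step2} show that $w\lesssim P/k$ on $[-3\ell,2\ell]$. They also show that the integrals of $w_1$ and $w_2$ over this interval are $\mathcal O(\ell P)$ and $\mathcal O(\sqrt kP)$. Now \eqref{eqn:R3}, with a cut-off $\chi$ supported there and equal to one on $[-2\ell,\ell]$, gives $\int_{-2\ell}^\ell|s|^2\lesssim\sqrt kP$.
\end{proof}

\section{The boundary layer at the junction}\label{sec:layer}

The next estimate says that a solution cannot occupy the level $n$ without carrying a comparable flux in the open levels. Both sides of the bound on the width come from it.

\begin{proposition}\label{prop:key}
There is $c_1\in(0,1)$ such that, for all large $n$, all $E$ satisfying \eqref{eqn:range} and $|E-k^2|\leq c_1k$, and all $v\in\Vc_E$,
\begin{equation*}
P_n\lesssim\sqrt k\,F,\qquad\text{and consequently}\qquad P\lesssim kF .
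\end{equation*}
\end{proposition}

We first study the limit problem, in the variable $X=x/\ell$. We use the Fourier transform $\hat f(p)=\int f(X)e^{-2\pi ipX}\dd X$. For $j=0,1,2$ let $\Hc^j$ be the domain of $(X^2-\partial_X^2)^{j/2}$, and let $\Hc^{-j}$ be its dual. These spaces are invariant under the Fourier transform, each $\Hc^{j+1}$ embeds compactly in $\Hc^j$, and
\begin{equation}\label{eqn:decay}
|f(X)|\lesssim\langle X\rangle^{-3/2}\|f\|_{\Hc^2}.
\end{equation}
Let $M$ be multiplication by $e^{i\pi X_+^2}$ and let $S$ be the Fourier multiplier $e^{i\pi p^2}$. They describe reflection in the upper boundary and passage across the strip. Both are bounded and invertible on $\Hc^j$ for $|j|\leq2$. Define
\begin{equation*}
\Bc\varphi(X)=\int\sin(\pi X_+^2+\pi p^2)\hat\varphi(p)e^{2\pi ipX}\dd p .
\end{equation*}
Then $2i\Bc=MS-M^{-1}S^{-1}$, and the transpose is given by $2i\Bc^{T}=SM-S^{-1}M^{-1}$.

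\begin{lemma}\label{lem:smooth}
There are operators $\mathcal K$ and $\mathcal K'$ such that every $\sigma\in\Hc^{-2}$ supported in $[-2,\infty)$ satisfies
\begin{equation*}
\sigma=\mathcal K\sigma+\mathcal K'\Bc^T\sigma .
\end{equation*}
Here $\mathcal K\colon\Hc^j\rightarrow\Hc^{j+1}$ is bounded for $-2\leq j\leq1$, and $\mathcal K'$ is bounded on $\Hc^j$ for $|j|\leq2$.
\end{lemma}

\begin{proof}
Put $\psi=M\sigma$, $U=S^{-2}M^{-2}$ and $g=2iS^{-1}\Bc^T\sigma$, so that $\psi=U\psi+g$. Let $\chi$ be smooth, equal to one near $[-2,\infty)$ and zero on $(-\infty,-3]$. Since $\psi=\chi\psi$, iterating once gives
\begin{equation*}
\psi=\chi U\chi U\chi\psi+(\chi+\chi U\chi)g .
\end{equation*}
It suffices to show that $\chi U\chi U\chi$ maps $\Hc^j$ to $\Hc^{j+1}$.

The kernel of $S^{-2}$ is $(2i)^{-1/2}e^{i\pi(X-Y)^2/2}$. Therefore
\begin{equation*}
2i\,\chi U\chi U\chi=e^{i\pi X^2/2}\mathcal A\,e^{i\pi X^2/2}M^{-2},
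\end{equation*}
where $\mathcal A$ has the kernel $\chi(X)\mathsf A(X+Z)\chi(Z)$ and
\begin{equation*}
\mathsf A(u)=\int\chi(Y)e^{-i\pi Y|Y|}e^{-i\pi Yu}\dd Y
\end{equation*}
is an oscillatory integral. We split it by a smooth partition of unity into a compactly supported part and a part supported in $Y\geq1$. In the first part the amplitude is $C^1$ and piecewise smooth, so its third derivative is a finite measure. In the second the phase has derivative $-\pi(2Y+u)$, which does not vanish for $u>0$. Integrating by parts, we see that $\mathsf A$ is smooth and that it and all its derivatives are $\mathcal O(u^{-3})$ as $u\rightarrow+\infty$.

Thus the kernel of $\mathcal A$ and all its derivatives are $\mathcal O((1+|X|+|Z|)^{-3})$. For $j=0,1$ the function $\langle X\rangle^{j+1}(1+|X|+|Z|)^{-3}\langle Z\rangle^{-j}$ is square integrable, so $\mathcal A$ maps $\Hc^j$ to $\Hc^{j+1}$. The kernel is symmetric, so the cases $j=-1,-2$ follow by duality. The remaining factors are bounded on each $\Hc^j$.
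\end{proof}

\begin{lemma}\label{lem:unique}
Let $\sigma=\sigma_0+\sigma_1$, where $\sigma_0\in\Hc^{-2}$ is supported in $[-2,\infty)$, and $\sigma_1$ is a smooth function supported in $(-\infty,-1]$ whose second derivative is a Schwartz function. If $\Bc^T\sigma=0$, then $\sigma=0$.
\end{lemma}

\begin{proof}
Since $M\sigma_1=\sigma_1$, the Fourier transform of $\Bc^T\sigma_1$ is $-(2\pi p)^{-2}\sin(\pi p^2)\widehat{\sigma_1''}$, which is a Schwartz function. As $\Bc^T\sigma_0=-\Bc^T\sigma_1$, four applications of Lemma \ref{lem:smooth} give $\sigma_0\in\Hc^2$.

Let $\rho=\sigma_0\sin(\pi X_+^2)$ and $\rho_1=\sigma_0\cos(\pi X_+^2)$, which lie in $\Hc^2$. The equation $\Bc^T\sigma=0$ is the identity between continuous functions
\begin{equation*}
\cos(\pi p^2)\hat\rho(p)=-\sin(\pi p^2)\hat\rho_1(p)+\frac{\sin(\pi p^2)}{4\pi^2p^2}\widehat{\sigma_1''}(p).
\end{equation*}
Hence $\hat\rho$ vanishes at every nonzero integer, and $4\pi\hat\rho(0)=\int\sigma_1''$. By its definition, $\rho$ vanishes at every integer. The Poisson summation formula applies because $\rho$ and $\hat\rho$ satisfy \eqref{eqn:decay}, and it gives $\hat\rho(0)=0$. So $\int\sigma_1''=0$, and $\sigma_1'$ is a Schwartz function.

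Now put $\psi_\pm=M^{\pm1}\sigma$. These functions are bounded and tend to zero at $+\infty$, and $g_\pm=\psi_\pm'$ lie in $L^1\cap L^2$. The equation gives $Sg_+=S^{-1}g_-$, so $|\hat g_+|=|\hat g_-|$. Thus $g_+$ and $g_-$ have the same autocorrelation, and
\begin{equation*}
\int\overline{\psi_\pm}\,\psi_\pm'\dd X=-\int_0^\infty\!\int\overline{g_\pm(X+u)}\,g_\pm(X)\dd X\dd u
\end{equation*}
does not depend on the sign. On the other hand,
\begin{equation*}
\overline{\psi_\pm}\psi_\pm'=\overline\sigma\sigma'\pm2\pi iX_+|\sigma|^2 .
\end{equation*}
Therefore $\sigma=0$ on $(0,\infty)$. Then $g_+=g_-=\sigma'$, and the equation becomes $\sin(\pi p^2)\widehat{\sigma'}=0$. So $\sigma'=0$, and $\sigma=0$.
\end{proof}

\begin{remark}
The use of Poisson summation depends on the radius of the wing being equal to the width of $\Omega_t$. In fact $\rho$ and $\hat\rho$ vanish at the square roots of all positive integers, which are the nodes of the interpolation formula of Radchenko and Viazovska \cite{RV}. We do not need their theorem.
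\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Suppose that the statement fails. Then there is a sequence of triples $(n,E,v)$, with $P_n\neq0$, along which
\begin{equation*}
n\rightarrow\infty,\qquad\epsilon:=\frac{E-k^2}{2k}\rightarrow0,\qquad\frac{\sqrt k\,F}{P_n}\rightarrow0 .
\end{equation*}
We may assume that the parity of $n$ is fixed. Let $\zeta(X)$ be smooth, zero for $X\leq-2$ and one for $X\geq-1$. Put $\Lambda=k^{2/11}$ and
\begin{equation*}
\sigma(X)=\frac{s(\ell X)}{k},\qquad\tilde\sigma=\zeta\sigma\mathbf 1_{X<\Lambda},\qquad\alpha=v_n(0),\qquad\beta=\ell v_n'(0).
\end{equation*}
We normalise $v$ by
\begin{equation}\label{eqn:norm}
\|\tilde\sigma\|_{\Hc^{-2}}+|\alpha|+|\beta|=1 .
\end{equation}
Then $P_n\lesssim k$ and $F=o(\sqrt k)$. With $\Theta=(P/k)^{1/2}$, Lemma \ref{lem:rough} gives
\begin{equation}\label{eqn:Theta}
\int_{-2}^{1/\ell}(1+X_+)\,b(\ell X)|\sigma|^2\dd X\lesssim\Theta^2,\qquad\Theta=o(k^{1/4}).
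\end{equation}

\emph{Step 1: the limit in the rectangle.} Let $r=n+j$ with $j\geq1$. Then $\Re\kappa_r\ell\gtrsim\sqrt j$, and $\kappa_r\ell\rightarrow2\pi\sqrt j$ for fixed $j$. For $0\leq X\leq1/\ell$,
\begin{equation*}
a_r(b(\ell X))=(-1)^{r+1}\sqrt2\sin(\pi X^2)+\mathcal O\big(j(1+X^4)/k\big).
\end{equation*}
The functions $\mathbf 1_{X>0}e^{-\kappa_r\ell X}\sin(\pi X^2)$ are uniformly bounded in $\Hc^2$. So \eqref{eqn:closed}, \eqref{eqn:norm} and \eqref{eqn:Theta} give $|v_{n+j}(0)|\lesssim1+j\Theta/k\lesssim j$. After passing to a subsequence, $\alpha$, $\beta$ and each $v_{n+j}(0)$ converge, to $\alpha_0$, $\beta_0$ and $d_j$, say.

For $-1\leq x\leq0$ the open levels satisfy
\begin{equation*}
\sum_{r<n}|v_r(x)|^2\lesssim\sum_{r<n}\frac{P_r}{|\xi_r|^2}\lesssim\frac{F}{\sqrt k}\rightarrow0 .
\end{equation*}
Also $v_n(\ell X)\rightarrow\alpha_0+\beta_0X$ locally uniformly in $X\leq 0$. Consequently, for each $R\geq1$ and all sufficiently large $n$,
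\begin{equation}\label{eqn:left}
\int_0^1|v(\ell X,y)|^2\dd y\lesssim R^2\quad\text{for }-2R\leq X\leq-1 .
\end{equation}
On $X<0$ we have $\sigma(X)=-\sqrt2\sum_r(-1)^r\frac rnv_r(\ell X)$. Against a fixed test function, two integrations by parts gain a factor $|\xi_r\ell|^{-2}\lesssim(n-r)^{-1}$ in an open level. By the Cauchy--Schwarz inequality the open levels then contribute $o(1)$. Hence $\sigma$ converges in the sense of distributions on $(-\infty,0)$ to
\begin{equation*}
\sigma_-(X)=(-1)^{n+1}\sqrt2\Big(\alpha_0+\beta_0X+\sum_{j\geq1}(-1)^jd_je^{2\pi\sqrt jX}\Big).
\end{equation*}

\emph{Step 2: the paraxial equation.} Let $\|\varphi\|_{\Hc^2}\leq1$. Let $\varphi_\Lambda$ be obtained from $\varphi$ by a smooth frequency cut-off, which is one for $|p|\leq\Lambda$ and zero for $|p|\geq2\Lambda$. Define
\begin{equation*}
\Phi(X,y)=\int\widehat{\varphi_\Lambda}(p)e^{2\pi ipX}\sin(\omega(p)y)\dd p,\qquad\omega(p)=\sqrt{E-2\pi kp^2}.
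\end{equation*}
As a function of $(x,y)$, this solves $(\Delta+E)\Phi=0$ and vanishes at $y=0$. Write $\Phi_b(X)=\Phi(X,b(\ell X))$ and $\zeta_R=\zeta(\cdot/R)$. Green's formula for $\zeta_Rv$ and $\Phi$, together with $k\ell^2=2\pi$, gives
\begin{equation}\label{eqn:green}
2\pi\int\zeta_R\,\sigma\,\Phi_b\dd X=\iint v(\ell X,y)\,(2\zeta_R'\Phi_X+\zeta_R''\Phi)\dd X\dd y .
\end{equation}
For $R=1$ the right side is $\mathcal O(\|\varphi\|_{\Hc^1})$, by \eqref{eqn:left} and Plancherel's theorem.

We compare the left side for $R=1$ with $\int\tilde\sigma\,\Bc\varphi$. On $|p|\leq2\Lambda$ we have $|\Im\omega|\lesssim1$, $|\omega'|\lesssim|p|$ and $|\omega''|\lesssim1$. Hence $\Phi(\cdot,y)$ is bounded in $\Hc^2$, uniformly in $y$. By \eqref{eqn:decay} and \eqref{eqn:Theta}, the region $X\geq\Lambda$ contributes $\mathcal O(\Lambda^{-3/2}\Theta)$. For $-2\leq X\leq\Lambda$, Taylor's formula gives
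\begin{equation*}
\omega(p)\,b(\ell X)=k+\epsilon-\pi p^2-\pi X_+^2+\mathcal O\big((1+p^4+X^4)/k\big).
\end{equation*}
Let $\Bc_\epsilon$ be defined like $\Bc$, with $\epsilon$ subtracted from the argument of the sine. Then, in this region,
\begin{equation*}
|\Phi_b(X)-(-1)^{n+1}\Bc_\epsilon\varphi_\Lambda(X)|\lesssim(\Lambda^{5/2}+X^4)/k ,
\end{equation*}
and by \eqref{eqn:Theta} this error contributes $\mathcal O(\Lambda^4\Theta/k)$. Replacing $\varphi_\Lambda$ by $\varphi$ costs $\mathcal O(\Lambda^{-2}\Theta)$, since $\|\varphi-\varphi_\Lambda\|_{L^2}\lesssim\Lambda^{-2}$ and $\|\tilde\sigma\|_{L^2}\lesssim\Theta$. Replacing $\Bc_\epsilon$ by $\Bc$ costs $\mathcal O(|\epsilon|)$, by \eqref{eqn:norm}. Since $\Lambda^{-3/2}=\Lambda^4/k=k^{-3/11}$ and $3/11>1/4$, we conclude that
\begin{equation}\label{eqn:parax}
\int\zeta\sigma\,\Phi_b\dd X=(-1)^{n+1}\int\tilde\sigma\,\Bc\varphi\dd X+o(1),
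\end{equation}
uniformly for $\|\varphi\|_{\Hc^2}\leq1$.

\emph{Step 3: passage to the limit.} By \eqref{eqn:green} and \eqref{eqn:parax}, $\Bc^T\tilde\sigma$ is the sum of a sequence bounded in $\Hc^{-1}$ and a sequence tending to zero in $\Hc^{-2}$. By Lemma \ref{lem:smooth} the same is true of $\tilde\sigma$. So along a subsequence $\tilde\sigma\rightarrow\sigma_0$ strongly in $\Hc^{-2}$, where $\sigma_0$ is supported in $[-2,\infty)$ and
\begin{equation}\label{eqn:nonzero}
\|\sigma_0\|_{\Hc^{-2}}+|\alpha_0|+|\beta_0|=1 .
\end{equation}

Put $\sigma_1=(1-\zeta)\sigma_-$, and fix $\varphi$ with $\hat\varphi\in C_0^\infty(\R)$. Then $\Phi$ and $\Phi_X$ decay faster than any power of $X$, uniformly in $y$ and $n$. By \eqref{eqn:left}, the right side of \eqref{eqn:green} is $\mathcal O(1/R)$ for large $n$. On the left side we write $\zeta_R=\zeta+\zeta_R(1-\zeta)$ for $R\geq2$. We apply \eqref{eqn:parax} to the first part. For the second we use Step 1, noting that $\Phi_b\rightarrow(-1)^{n+1}\Bc\varphi$ in $C^\infty(-\infty,0)$. Letting $n\rightarrow\infty$ and then $R\rightarrow\infty$, we obtain $\int(\sigma_0+\sigma_1)\Bc\varphi=0$.

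Such $\varphi$ are dense in the Schwartz space, so Lemma \ref{lem:unique} gives $\sigma_0+\sigma_1=0$. In particular $\sigma_-$ vanishes on $(-\infty,-2)$, and hence on $(-\infty,0)$ by analyticity. Thus $\alpha_0=\beta_0=0$, $\sigma_1=0$ and $\sigma_0=0$. This contradicts \eqref{eqn:nonzero}.
\end{proof}

\section{Proof of Theorem \ref{thm:width}}\label{sec:width}

We first let the closed levels extend to infinity, so that they no longer depend on $t$. Let $\widetilde H_t$ be the operator associated with the form $\int|\nabla u|^2$ on
\begin{equation*}
\{u\in H^1_0(\Omega_\infty)\colon u_r(x)=0\text{ for }x\leq-t\text{ and }r\leq n\},
\end{equation*}
acting in the $L^2$ closure of this space.

\begin{lemma}\label{lem:freeze}
Let $E$ satisfy \eqref{eqn:range}, and let $(H_t-E)u=g$ with $g=0$ or $g=\phi_{n,m}$. Then there is $\tilde u$ in the domain of $\widetilde H_t$ with
\begin{equation*}
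\|\tilde u-u\|+\|(\widetilde H_t-E)\tilde u-g\|\lesssim e^{-c\sqrt k}\|u\|
\end{equation*}
for some $c>0$.
\end{lemma}

\begin{proof}
For $r>n$, the function $u_r$ is a multiple of $\sinh\kappa_r(x+t)$ on $(-t,0)$. Its $H^1$ norm on $(-t,-t/3)$ is therefore $\mathcal O(e^{-c|\kappa_r|})$ times its $L^2$ norm on $(-t,0)$. Multiply these components by a smooth function that is zero for $x\leq-2t/3$ and one for $x\geq-t/3$, and leave the others unchanged.
\end{proof}

Now let $\tau=n^{-1/2}$ and $J=[t_0-\tau,t_0+\tau]$, and put $z=\lambda+i\delta$. We allow $t$ to vary in the half-disc
\begin{equation*}
\mathcal D=\{t\in\mathbb C\colon|t-t_0|\leq2\tau,\ \Im t\geq0\},
\end{equation*}
and we take $E=E_{n,m}(t)+z$. If $c_0$ is small, then Proposition \ref{prop:key} applies to these energies. Note that
\begin{equation}\label{eqn:ImE}
\Im E\geq\delta-Cc_0^2k\Im t .
\end{equation}
On the functions in $H^1(W)$ that vanish on $\partial W\setminus\{x=0\}$, consider the bounded form
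\begin{equation*}
q_t[v,u]=\int_W(\nabla v\cdot\nabla\overline u-Ev\overline u)+\sum_{r\neq n}D_rv_r(0)\overline{u_r(0)},
\end{equation*}
where $D_r=\xi_r\cot(\xi_rt)$ for $r<n$ and $D_r=\kappa_r$ for $r>n$.

\begin{proposition}\label{prop:G}
If $c_0$ is small, then for every $t\in\mathcal D$ there is a unique $v$ with $q_t[v,u]=\overline{u_n(0)}$ for all $u$. The function $G(t)=v_n(0)$ is analytic near $\mathcal D$, has positive imaginary part on $\mathcal D$, and satisfies
\begin{equation}\label{eqn:G}
\Im G\gtrsim(\Im t)\,(1+k|G|^2).
\end{equation}
\end{proposition}

\begin{proof}
For $r<n$ we have $\Im\xi_r=\Im E/(2\Re\xi_r)$. Treating the two signs of $\Im E$ separately and using \eqref{eqn:ImE}, we find that
\begin{equation*}
\Im(\xi_rt)\gtrsim\sqrt k\Im t+|\Im\xi_r| .
\end{equation*}
The right side is positive and $\mathcal O(1)$. In particular $q_t$ is analytic near $\mathcal D$. For $\Im\vartheta>0$,
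\begin{equation*}
-\Im\cot\vartheta=\tfrac12\tanh(2\Im\vartheta)(1+|\cot\vartheta|^2),\qquad|\Re\cot\vartheta|\leq\tfrac12(1+|\cot\vartheta|^2).
\end{equation*}
Since $\Re\xi_r$ is large, it follows that
\begin{equation}\label{eqn:Dr}
-\Im D_r\gtrsim\sqrt k\,(\Im t)\,|\xi_r|\,(1+|\cot\xi_rt|^2).
\end{equation}

Suppose that $q_t[v,u]=\gamma\,\overline{u_n(0)}$ for all $u$, with a constant $\gamma$. Then $v$ extends to an element of $\Vc_E$ with $v_n'(0)=-\gamma$ and $v_r'(0)=D_rv_r(0)$ for $r\neq n$. We have
\begin{equation*}
-\Im q_t[v,v]=-\sum_{r<n}\Im D_r\,|v_r(0)|^2+\Im E\,\Big(\|v\|^2_{L^2(W)}+\sum_{r>n}\frac{|v_r(0)|^2}{2\Re\kappa_r}\Big).
\end{equation*}
By \eqref{eqn:Dr}, the first term is at least a constant times $\sqrt k(\Im t)F$. By Lemma \ref{lem:rough} and Proposition \ref{prop:key}, the bracket is $\mathcal O(k^{-3/2}P)=\mathcal O(k^{-1/2}F)$. So \eqref{eqn:ImE} gives, for small $c_0$,
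\begin{equation}\label{eqn:diss}
-\Im q_t[v,v]\gtrsim\sqrt k\,(\Im t)F+\delta\|v\|_{L^2(W)}^2 .
\end{equation}
If $\gamma=0$, this forces $v=0$. The form $q_t$ is coercive up to a compact term, so the Fredholm alternative gives existence, uniqueness and analyticity.

For $\gamma=1$ we have $q_t[v,v]=\overline G$ and $P_n=1+k|G|^2$. The remaining claims follow from \eqref{eqn:diss} and Proposition \ref{prop:key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:width}]
Put $\xi^2=E-k^2=\pi^2m^2/t^2+z$ and define
\begin{equation*}
R=\xi\cot(\xi t)-\frac{2\pi^2m^2}{t^3z},\qquad g=\frac1G+R,\qquad\Sigma=\frac{2\pi^2m^2}{t^3g}.
\end{equation*}
The partial fraction expansion of the cotangent gives
\begin{equation*}
tR=3+\sum_{j\geq1,\ j\neq m}\Big(2+\frac{2\pi^2j^2}{\pi^2(m^2-j^2)+zt^2}\Big).
\end{equation*}
So $\Im R\leq0$ for real $t$. As a function of $zt^2$, the quantity $tR$ is analytic on the closed disc of radius $2m$. By its definition it is $\mathcal O(m)$ on the boundary of this disc, and hence inside. For small $c_0$ we have $|zt^2|\leq m$, so $|R|+|\partial_tR|\lesssim m$ and $\Im R\leq Cm\Im t$.

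By Proposition \ref{prop:G} we now have $-\Im g>0$ on $\mathcal D$, and
\begin{equation*}
-\Im g\gtrsim(\Im t)\,(|G|^{-2}+k)\gtrsim\sqrt k\,(\Im t)\,|g| .
\end{equation*}
The factor $t^{-3}$ changes the argument by only $\mathcal O(\Im t)$. Hence $\Sigma$ is analytic near $\mathcal D$, and $\Im\Sigma\gtrsim\sqrt k(\Im t)|\Sigma|$ on $\mathcal D$. At the point $t_*=t_0+i\tau$, the bound \eqref{eqn:G} gives $|G|\asymp k^{-1/2}$, and so $|g|\asymp\sqrt k$. Thus
\begin{equation}\label{eqn:Sigma}
\Im\Sigma(t_*)\asymp|\Sigma(t_*)|\asymp\Gamma_{n,m}.
\end{equation}

Next we identify $\Sigma$ for real $t$. Write $\phi_{n,m}=f(x)a_n(y)$, so that $f(0)=0$ and $f'(0)^2=2\pi^2m^2/t^3$, where $f'(0)$ is the left derivative. Let $u=(\widetilde H_t-E)^{-1}\phi_{n,m}$. Uniqueness in Proposition \ref{prop:G} gives $u_n(0)=-Gu_n'(0)$. On $(-t,0)$, the function $u_n+f/z$ is a multiple of $\sin\xi(x+t)$. Therefore
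\begin{equation*}
u_n(0)\Big(\frac1G+\xi\cot\xi t\Big)=\frac{f'(0)}z .
\end{equation*}
Integrating $-u_n''-\xi^2u_n=f$ against $f$ gives $z\int u_nf=u_n(0)f'(0)-1$. Eliminating $u_n(0)$, we find that
\begin{equation*}
\int u\,\phi_{n,m}=\Psi(t),\qquad\text{where }\Psi=-\frac1{z+\Sigma}.
\end{equation*}
By Lemma \ref{lem:freeze}, and since $\delta\geq n^{-2}$, it follows that for some $c>0$
\begin{equation}\label{eqn:stieltjes}
\int\frac{\mathrm d\mu^t_{n,m}(\lambda')}{\lambda'-z}=\Psi(t)+\mathcal O(e^{-c\sqrt k}),\qquad t\in J .
\end{equation}

The function $\Psi$ is analytic near $\mathcal D$, and $0\leq\Im\Psi\leq1/\delta$ on $\mathcal D$. If $h$ is non-negative and harmonic on $\mathcal D$, the Poisson formula for the half-disc gives
\begin{equation}\label{eqn:poisson}
\frac1{|J|}\int_Jh(t)\dd t\lesssim h(t_*),
\end{equation}
with an absolute constant, by scaling.

Take first $h=\Im\Psi$. Then $h(t_*)\leq1/\Im\Sigma(t_*)$, while $\mu^t_{n,m}([\lambda-\delta,\lambda+\delta])$ is at most $2\delta$ times the imaginary part of the left side of \eqref{eqn:stieltjes}. With \eqref{eqn:Sigma} and \eqref{eqn:poisson} this proves \eqref{eqn:wide}.

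Finally take $\lambda=0$ and
\begin{equation*}
h=1-\delta\Im\Psi=\Re\frac{\Sigma}{i\delta+\Sigma}.
\end{equation*}
Then $h(t_*)\leq|\Sigma(t_*)|/\delta$. For $t\in J$, up to an exponentially small error,
\begin{equation*}
h(t)=\int\frac{\lambda'^2}{\lambda'^2+\delta^2}\dd\mu^t_{n,m}(\lambda')\geq\tfrac12\,\mu^t_{n,m}\big(\R\setminus[-\delta,\delta]\big).
\end{equation*}
This proves \eqref{eqn:narrow}.
\end{proof}

\section{Proof of Theorem \ref{thm:count}}\label{sec:count}

For the lower bound we must show that a short window around $E_{n,m}(t)$ rarely contains two eigenvalues. We impose a Neumann condition on both sides of $x=0$, in the level $n$ only. In terms of forms, we allow $u_n$ to jump at $x=0$. This turns $\widetilde H_t$ into a direct sum $K_t\oplus A_t$. Here $A_t=-\partial_x^2+k^2$ acts on $(-t,0)$, with a Dirichlet condition at $-t$ and a Neumann condition at $0$, and $K_t$ acts on the wing and the remaining levels.

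The spectrum of $K_t$ below $\pi^2(n+1)^2$ is discrete, by Neumann bracketing at $x=0$. An eigenfunction with eigenvalue $E\in[k^2-c_1k,k^2+c_1k]$ extends to an element $v\in\Vc_E$ with
\begin{equation}\label{eqn:Keig}
v_n'(0)=0,\qquad v_r(x)=c_r\,\xi_r^{-1}\sin\xi_r(x+t)\quad\text{for }x\leq0,\ r<n .
\end{equation}
After a change of variable in the open levels, $K_t$ is an analytic family of self-adjoint operators. So its discrete eigenvalues, and real normalised eigenfunctions, can be chosen locally analytic in $t$ \cite[Chapter VII]{Kato}. First-order perturbation theory (Hadamard's formula) shows that the eigenvalue has derivative $-\gamma$, where $\gamma=\sum_{r<n}c_r^2$. Lemma \ref{lem:rough} and Proposition \ref{prop:key} show that $\gamma>0$.

\begin{lemma}\label{lem:wegner}
Let $I\subset[k^2-c_1k,k^2+c_1k]$ be a closed interval, and let $J$ be as in Theorem \ref{thm:width}. Then
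\begin{equation*}
|\{t\in J\colon\spec K_t\cap I\neq\emptyset\}|\lesssim|I|\,|J|\,(\log n)^2 .
\end{equation*}
\end{lemma}

\begin{proof}
For $t$ in this set let $E_*(t)$ be the lowest eigenvalue of $K_t$ in $I$. This function is piecewise analytic. By a change of variables, the measure of the set equals
\begin{equation}\label{eqn:area}
\int_I\sum_{i\colon E_*(t_i)=E}\frac1{\gamma_i}\dd E ,
\end{equation}
where $-\gamma_i$ is the derivative of $E_*$ at $t_i$. Fix $E$. The $t_i\in J$ are distinct. Let $v^i$ be the corresponding normalised eigenfunctions, with coefficients $c^i_r$ as in \eqref{eqn:Keig}. We claim that for all real numbers $\alpha_i$
\begin{equation}\label{eqn:bessel}
F\Big(\sum_i\alpha_iv^i\Big)\leq8|J|\sum_i\alpha_i^2\gamma_i .
\end{equation}

Green's formula in $W$ gives $\sum_{r<n}c_r^ic_r^j\,\xi_r^{-1}\sin\xi_r(t_i-t_j)=0$. So the vector-valued functions $\psi^i$ with components $\psi^i_r(u)=c_r^ie^{i\xi_rt_iu}$ are orthogonal in $L^2([-1,1];\mathbb C^{n-1})$, and $\|\psi^i\|^2=2\gamma_i$. Moreover
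\begin{equation*}
P_r\Big(\sum_i\alpha_iv^i\Big)=\Big|\sum_i\alpha_i\psi_r^i(1)\Big|^2 .
\end{equation*}
Let $t_0$ be the centre of $J$, and put $l_r=(\xi_r|J|)^{-1}\leq1$. Then
\begin{equation*}
\frac1{l_r}\int_{1-l_r}^1\psi^i_r(u)e^{i\xi_rt_0(1-u)}\dd u=\eta_i\,\psi^i_r(1),\qquad\eta_i=\int_0^1e^{-i(t_i-t_0)u/|J|}\dd u .
\end{equation*}
The number $\eta_i$ does not depend on $r$, and $|\eta_i|\geq1/2$. By the Cauchy--Schwarz inequality,
\begin{equation*}
\frac1{\xi_r}P_r\Big(\sum_i\alpha_iv^i\Big)\leq|J|\int_{-1}^1\Big|\sum_i\frac{\alpha_i}{\eta_i}\psi^i_r(u)\Big|^2\dd u .
\end{equation*}
Summing over $r$ and using orthogonality proves \eqref{eqn:bessel}.

Suppose now that a real linear functional $L$ satisfies $|L(v)|^2\leq BP(v)$ for real $v\in\Vc_E$. Taking $\alpha_i=L(v^i)/\gamma_i$ in \eqref{eqn:bessel} and using $P\lesssim kF$, we obtain
\begin{equation}\label{eqn:dual}
\sum_i\frac{|L(v^i)|^2}{\gamma_i}\lesssim Bk|J| .
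\end{equation}
We apply this to $L(v)=v_r(x)$, and write $B=B_r(x)$. Since $a_r(b(x))^2\lesssim\min(1,r^2x^4)$, we have
\begin{equation*}
\int_0^1\frac{a_r(b(x))^2}{xb(x)}\dd x\lesssim\log(2+r).
\end{equation*}
By Lemma \ref{lem:rough}, \eqref{eqn:open} and \eqref{eqn:closed}, we may therefore take
\begin{equation*}
B_r(x)\lesssim\xi_r^{-2}\log n\quad(r<n),\qquad\int_\R B_r(x)\dd x\lesssim\kappa_r^{-3}\log r\quad(r>n),
\end{equation*}
and $B_n(x)\lesssim1/k$ for $x\geq0$.

The norm of $v^i$ involves the open levels on a bounded interval, the level $n$ on $(0,1)$, and the closed levels on the whole line. We integrate \eqref{eqn:dual} over these ranges and sum over $r$. Since $\sum_{r<n}\xi_r^{-2}\lesssim k^{-1}\log n$ and $\sum_{r>n}\kappa_r^{-3}\log r\lesssim k^{-3/2}\log n$, we obtain
\begin{equation*}
\sum_i\gamma_i^{-1}\lesssim|J|(\log n)^2 .
\end{equation*}
Inserting this in \eqref{eqn:area} proves the lemma.
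\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
For each $n$ we cover $T$ by $\mathcal O(\sqrt n)$ intervals $J$ as in Theorem \ref{thm:width}. Choose $c\leq c_0$ with $Ac\leq c_0/2$.

We begin with the upper bounds. Let $n$ be large and $n^{1/4}\leq m\leq c\sqrt n$. By \eqref{eqn:pred}, on $J\cap T$ the function $\mathcal E_{n,m}-E_{n,m}$ stays within $\mathcal O(1)$ of a constant $\lambda$ with $|\lambda|\leq c_0m/2$. If $(n,m)$ is realised at $t\in J\cap T$, then
\begin{equation*}
\mu^t_{n,m}([\lambda-\delta,\lambda+\delta])\geq\theta,\qquad\delta=d+\mathcal O(1).
\end{equation*}
By \eqref{eqn:wide}, the set of $t\in T$ at which $(n,m)$ is realised has measure $\mathcal O(\sqrt n/m^2)$. Hence
\begin{equation*}
\int_TN_t(E)\dd t\lesssim\sum_{n\leq\sqrt E}\ \sum_{m\geq1}\min\Big(1,\frac{\sqrt n}{m^2}\Big)\lesssim E^{5/8}.
\end{equation*}
By Markov's inequality and the Borel--Cantelli lemma, for almost every $t$ we have $N_t(2^j)\leq j^22^{5j/8}$ for all large $j$. Since $N_t$ is monotone, the pointwise upper bound follows.

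For the lower bound let $\delta=(\log n)^{-4}$ and $m\leq n^{1/4}(\log n)^{-4}$, so that $\Gamma_{n,m}\leq\delta^2$. Call $(n,m)$ \emph{good} at $t$ if
\begin{equation*}
\mu^t_{n,m}([-\delta,\delta])\geq1-(\log n)^{-2}\quad\text{and}\quad\operatorname{dist}(E_{n,m}(t),\spec K_t)>2\delta .
\end{equation*}
By \eqref{eqn:narrow} and Markov's inequality, the first condition fails on a subset of $T$ of measure $\mathcal O((\log n)^{-2})$. On each $J$ the function $E_{n,m}$ varies by $\mathcal O(\Gamma_{n,m})=o(\delta)$. So Lemma \ref{lem:wegner}, with $|I|=6\delta$, gives the same bound for the second condition.

Suppose that $(n,m)$ is good at $t$ and that $n$ is large. We claim that $H_t$ has at most one eigenvalue, counted with multiplicity, within $\delta$ of $E_{n,m}(t)$. Otherwise Lemma \ref{lem:freeze} provides a two-dimensional subspace of the domain of $\widetilde H_t$ on which
\begin{equation*}
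\|(\widetilde H_t-E_{n,m}(t))u\|\leq2\delta\|u\| .
\end{equation*}
This subspace contains some $u\neq0$ with $u_n'(0)=0$. Such a function lies in the domain of $K_t\oplus A_t$, and the two operators agree on it. So $K_t\oplus A_t$ has spectrum within $2\delta$ of $E_{n,m}(t)$. This is impossible for $K_t$, by the second condition. It is impossible for $A_t$, whose eigenvalues $k^2+\pi^2(j-\frac12)^2/t^2$ stay at a distance $\gtrsim1$ from $E_{n,m}(t)$. The claim follows.

By the first condition there is then exactly one such eigenvalue, and its normalised eigenfunction satisfies $|(u,\phi_{n,m})|^2\geq1-(\log n)^{-2}$. Since $\delta+A\Gamma_{n,m}\rightarrow0$, good pairs with large $n$ are realised.

Finally, there are $\asymp2^{5j/4}j^{-4}$ pairs with $2^j\leq n<2^{j+1}$ and $m\leq n^{1/4}(\log n)^{-4}$. Let $f_j(t)$ be the proportion of them that are not good at $t$. We have shown that $\int_Tf_j\dd t\lesssim j^{-2}$. Hence $\sum_jf_j(t)<\infty$, and so $f_j(t)\rightarrow0$, for almost every $t\in T$. This gives both the density one statement and the lower bound for $N_t(E)$.
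\end{proof}

\end{document}
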